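# Global well-posedness of the Coulomb Lenard–Balescu equation for large isotropic data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the spatially homogeneous Lenard–Balescu equation with Coulomb interaction has a global classical solution for every positive, bounded, locally Hölder, radial datum of finite mass and energy. For data with polynomial, stretched exponential or Gaussian tails, the radial solution is unique, conserves energy and satisfies the H-theorem. No smallness or monotonicity is assumed. The proof builds on the comparison principle for the mass function used by Gualdani and Guillen for the Landau and Krieger–Strain equations.

## 1. Introduction

The Lenard–Balescu equation [2, 11] describes collisions in a plasma with self-consistent dynamical screening. In the normalization of [14], it reads

$$
\partial_tF=\nabla\cdot\int_{\mathbb R^3}B\,(F_*\nabla F-F\nabla_*F_*)\,dv_*,\qquad F(0)=F_0,\tag{1}
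$$

where $F=F(t,v)$, $F_*=F(t,v_*)$, and

$$
B=\int_{|k|\le k_0}\frac{k\otimes k}{|k|^4}\,\frac{\delta(k\cdot(v-v_*))}{|\varepsilon(k,k\cdot v)|^2}\,dk,\qquad
\varepsilon(k,k\cdot v)=1+\frac1{|k|^2}\int\frac{k\cdot\nabla F(v_*)}{k\cdot(v-v_*)-i0}\,dv_* .
$$

The cutoff $k_0\in(0,\infty)$ is part of the physical model and is arbitrary here. There is no cutoff at small $k$.

### Previous results

For the Coulomb interaction, the known results concern the linearized equation. Merchant and Liboff [12] studied its spectrum. Strain [14] proved decay for it, and showed that at a Maxwellian the kernel $B$ grows almost like $e^{|v|^2/2}$, because $\varepsilon$ nearly vanishes.

For smooth short-range potentials this degeneracy is absent. In that setting Duerinckx and Winter [6] proved global well-posedness near a Maxwellian and local well-posedness for large stable data. Jung and Nguyen [9] extended the perturbative result to a periodic box. For the Coulomb case, [6] states that "even local well-posedness close to Maxwellian remains an open question". See [3] for a recent account of the literature.

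Setting $\varepsilon\equiv1$ gives, up to a divergent constant, the Landau equation. Its global regularity was proved by Guillen and Silvestre [8]. Their theorem concerns kernels independent of $F$ and does not apply to (1).

### New results

Write $r=|v|$ and $\langle r\rangle=(1+r^2)^{1/2}$. An *isotropic classical solution* on $[0,T]$ is a positive, bounded, radial function $F$ such that:

- $F$ is Hölder continuous on compact subsets of $[0,T]\times\mathbb R^3$;
- for $t>0$, the derivatives $\partial_tF,\nabla F,\nabla^2F$ are continuous and (1) holds;
- the mass $\int F$ is constant and the energy $\int|v|^2F$ is bounded.

The solution is *global* if this holds for every $T$.

**Theorem 1.** *Let $F_0$ be positive, bounded, radial and locally Hölder continuous, with $\int\langle v\rangle^2F_0<\infty$. Then (1) has a global isotropic classical solution. It is $C^\infty$ in $v$ for $t>0$, and $\varepsilon$ never vanishes.*

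**Theorem 2.** *Let $F_0$ be as in Theorem 1.*

*(a) If $\int_{|v_*|>|v|}F_0(v_*)\,dv_*\le C\langle v\rangle^3F_0(v)$, then every isotropic classical solution conserves energy, and $\int F\log F$ is nonincreasing.*

*(b) Let $w=\langle v\rangle^{-\kappa}e^{-\nu\langle v\rangle^s}$, where $0\le s\le2$, $\nu>0$, $\kappa\in\mathbb R$, and $\kappa>5$ if $s=0$. Suppose that $F_0\in C^1$ and*

$$C^{-1}w\le F_0\le Cw,\qquad|\nabla F_0|\le C\langle v\rangle^{s-1}w .$$

*Then the hypothesis of (a) holds and the isotropic classical solution is unique. It satisfies $C_T^{-1}w\le F\le C_Tw$ on each interval $[0,T]$.*

To our knowledge, these are the first existence and uniqueness theorems for the nonlinear Coulomb equation (1), even for short times. In the isotropic class they answer the question in [6], globally in time and for data of any size. We do not treat anisotropic data or long-time behavior.

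### Method

Gualdani and Guillen [7] observed that the mass in a ball solves a one-dimensional parabolic equation. An inequality between its nonlocal drift and diffusion then makes powers of $r$ into barriers. This gave global solutions of the Krieger–Strain model, but only a conditional result for the Landau equation.

We show that dynamical screening supplies such an inequality for (1): *the square of the friction is controlled by the diffusion* (Lemma 4(a)). Mass comparison then excludes concentration.

Equation (1) has a second difficulty, with no Landau counterpart: its kernel can be as large as $1/F$. We handle this with a nonlinear barrier for the logarithmic derivative of the exterior mass (Lemma 6).

## 2. The isotropic equation

### Reduction

Write $F(v)=f(|v|)$ with $f$ even. Set $K=k_0^2$, $\ell(r)=\log(2+r)$, and

$$
M(r)=\int_0^rx^2f\,dx,\quad m=M(\infty),\quad Y=m-M,\quad G(u)=\int_{|u|}^\infty xf\,dx .
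$$

The marginal of $F$ in any direction $\omega\in S^2$ is $2\pi G(u)$. The marginal of $\omega\cdot\nabla F$ is its derivative, $-2\pi uf(u)$. The $v_*$-integrals in (1) involve only these marginals and are understood in this way.

Let $\mathcal Cg(u)=\int_{\mathbb R}g(x)(x-u-i0)^{-1}dx$ and $\chi=\mathcal C[2\pi xf]$. Then

$$
\operatorname{Im}\chi(u)=2\pi^2uf(u),\qquad\chi(0)=4\pi\int_0^\infty f\,dx,\qquad\chi(-u)=\overline{\chi(u)} .\tag{2}
$$

For $k=|k|\omega$ we have $\bar\varepsilon=1+|k|^{-2}\chi(\omega\cdot v)$. By (2), $\varepsilon\neq0$ when $f>0$. This is the classical linear stability of isotropic plasmas.

For $0\le\eta\le1$ define

$$
\Lambda_\eta(z)=4\pi^2\int_0^K\frac{\lambda\,d\lambda}{|\lambda+z|^2+\eta},\qquad L(u)=\Lambda_\eta(\chi(u)).
$$

Take $\eta=0$ for now. In polar coordinates for $k$, with $\lambda=|k|^2$, the flux in (1) is

$$
\frac1{4\pi}\int_{S^2}\omega\,L(u)\big[G(u)\,\omega\cdot\nabla F(v)+uf(u)F(v)\big]\,d\omega,\qquad u=\omega\cdot v .
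$$

Under $d\omega$, the variable $u$ has density $2\pi/r$ on $[-r,r]$. Hence (1) is the case $\eta=0$ of

$$
\partial_tF=\nabla\cdot(\tilde a\nabla F+bvF),\qquad\tilde a=a+\eta,\tag{3}
$$

where

$$
a=\frac1{r^3}\int_0^ru^2LG\,du,\qquad b=\frac1{r^3}\int_0^ru^2Lf\,du .
$$

The isotropic equation has been studied numerically since [4].

We define *$\eta$-solutions* of (3) exactly as we defined isotropic classical solutions. Note that

$$
ra_r=LG-3a,\qquad\nabla\cdot(bv)=Lf .\tag{4}
$$

Integrating (3) over a ball gives $\mathcal PM=\mathcal PY=0$, where

$$
\mathcal Ph=h_t-\tilde a\,h_{rr}-\Big(rb-\frac{2\tilde a}r\Big)h_r .
$$

This operator has no zeroth-order term. The weak comparison principle therefore holds on every rectangle $[0,T]\times[0,R]$, without bounds on the coefficients.

### Standard tools

**(H)** The operator $\mathcal C$ is bounded on $L^2(\mathbb R)$ and is of weak type $(1,1)$ [13]. By Privalov's theorem, it is bounded in $C^{n,\alpha}$, $0<\alpha<1$, on functions supported in a fixed interval.

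In (P1) and (P2), $U$ is a bounded weak solution of $U_t=\nabla\cdot(A\nabla U+\beta U)$, with measurable coefficients satisfying $0<c\le A\le C$ and $|\beta|\le C$.

**(P1)** (De Giorgi–Nash–Moser, [10, Ch. III].) Suppose the equation holds on $[0,T]\times B_2$. Then some Hölder norm of $U$ on $[0,T]\times B_1$ is at most $C'(\sup_t\|U\|_{L^1(B_2)}+\|U(0)\|_{C^{\alpha_0}(B_2)})$. The exponent and $C'$ depend only on $c,C,\alpha_0$.

**(P2)** ([1].) On $\mathbb R^3$, bounded data have a unique bounded weak solution. It is given by a positive, mass-preserving kernel with a Gaussian upper bound depending only on $c,C,T$.

**(P3)** (Schauder estimates.) Let $U_t=\nabla\cdot(A\nabla U+J)$ in a cylinder, with $A\ge c>0$ and $A,J\in L^\infty_tC^{n,\alpha}_v$. On smaller cylinders,

$$\|U\|_{L^\infty_tC_v^{n+1,\alpha}}\le C\big(\|U\|_\infty+\|J\|_{L^\infty_tC_v^{n,\alpha}}\big),$$

where $C$ depends on $A$ only through $c$ and its norm. See [5] for $n=0$. The general case follows by difference quotients.

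### The coefficients

**Lemma 3.** *Fix $R\ge1$, $n\ge0$, $\alpha\in(0,1)$ and $A>0$. Consider pairs $(F,\eta)$, with $F\ge0$ radial and continuous, such that*

$$\|F\|_{L^1}+\|F\|_{C^{n,\alpha}(B_{R+1})}\le A,\qquad\eta+\inf_{B_R}F\ge1/A .$$

*Then $L,a,b$ are uniformly bounded in $C^{n,\alpha}(B_R)$. As elements of $C(\overline{B_R})$, they depend continuously on $(F,\eta)$, with locally uniform convergence for $F$.*

*Proof.* Split $xf$ smoothly into parts supported in $|x|<R+1$ and in $|x|>R+\frac12$. By (H) and the mass bound, $\chi$ and $G$ are bounded in $C^{n,\alpha}([-R,R])$. The region $|x|>S$ contributes $O(1/S)$ to them. Together with (H) and interpolation in $C^{\alpha/2}$, this gives their continuous dependence on $F$.

If $\eta\ge1/(2A)$, then $\Lambda_\eta$ is smooth on $\mathbb C$ with uniform bounds. Otherwise (2) gives $\chi(0)\ge c$ and $|\operatorname{Im}\chi(u)|\ge c|u|$. By equicontinuity, $\chi([-R,R])$ then lies in a fixed compact subset of $\mathbb C\setminus[-K,0]$, where $\Lambda_\eta(z)$ is smooth in $(z,\eta)$. This proves the claims for $L(u)$.

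An even $C^{n,\alpha}$ function defines a radial $C^{n,\alpha}$ function, as one sees by subtracting its Taylor polynomial at $0$. Finally, $a(v)=\int_0^1x^2(LG)(xv)\,dx$, and similarly for $b$. ∎

For $\operatorname{Im}z>0$, direct integration gives

$$
\Theta(z):=(\operatorname{Im}z)\Lambda_0(z)=4\pi^2\operatorname{Im}\big[z\log(1+K/z)\big].\tag{5}
$$

Thus $\Theta$ is harmonic. The integral defining $\Lambda_0$ shows that $0<\Theta\le4\pi^3K$ and $(\operatorname{Im}z)^2\Lambda_0\le2\pi^2K^2$. Since $\Lambda_\eta\le\Lambda_0$, (2) yields the *screening bounds*

$$
uLf\le C,\qquad u^2Lf^2\le C\qquad(u>0),\tag{6}
$$

where $C$ depends only on $k_0$.

**Lemma 4.** *Let $F$ be positive, radial and locally Hölder, with finite mass and energy. The following hold uniformly in $\eta\in[0,1]$.*

*(a) $rb\le C$ and $(rb)^2\le Ca/G$, with $C=C(k_0)$.*

*(b) If $I=\int_0^\infty f\,dr$, then $a\ge c(1+I)^{-2}G$, with $c=c(k_0)>0$.*

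*(c) If $M\le Ar^3$, then $b\le C\langle r\rangle^{-3}\ell(r)$. Here $C$ depends only on $k_0$, $A$, upper and lower bounds for the mass, and an upper bound for the energy.*

*Proof.* (a) The first bound follows from (6). Since $G$ decreases, Cauchy–Schwarz and (6) give

$$
(r^3b)^2\le r^3a\int_0^r\frac{u^2Lf^2}{G}\,du\le\frac{Cr^4a}{G(r)} .
$$

(b) Let $u\in[r/2,r]$. The region $|x|>2r$ contributes $\int_{2r}^\infty4\pi x^2f\,(x^2-u^2)^{-1}dx\le CI$ to $\chi(u)$. The remaining part of $2\pi xf$ has $L^1$ norm at most $8\pi rI$. By the weak $(1,1)$ inequality, $|\chi|\le CI$ on at least half of $[r/2,r]$. On that set $L\ge c(1+I)^{-2}$ and $G(u)\ge G(r)$, which proves (b).

(c) The function

$$X(\zeta)=\int_{\mathbb R^3}\frac{F(v)}{|v|^2-\zeta}\,dv$$

maps the upper half-plane holomorphically into itself. Its boundary value at $\zeta=u^2$, $u>0$, is $\chi(u)$. So $\Theta\circ X$ is bounded, positive and harmonic, with boundary value at least $2\pi^2uLf$ at $u^2$. The Poisson formula gives

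$$
\Theta(X(ir^2))\ge\frac1{2\pi r^2}\int_0^r2\pi^2uLf\cdot2u\,du=2\pi rb(r).
$$

Put $z=X(ir^2)$. Then $\operatorname{Re}z>0$, so $\Lambda_0(z)\le2\pi^2\log(1+K^2/|z|^2)$. By Jensen's inequality,

$$
\sqrt2\,|z|\ge\operatorname{Re}z+\operatorname{Im}z\ge\int\frac{F}{|v|^2+r^2}\,dv\ge c\langle r\rangle^{-2}.
$$

Hence $\Lambda_0(z)\le C\ell(r)$. Integration by parts and $M(x)\le\min(Ax^3,m)$ give

$$
\operatorname{Im}z=4\pi\int_0^\infty\frac{r^2\,dM(x)}{x^4+r^4}\le C\min(r,r^{-2}).
$$

Multiplying the last two bounds proves (c). ∎

## 3. Two estimates for solutions

We write $\zeta_n(v)=\zeta(v/n)$, where $\zeta$ is a smooth, radially nonincreasing cutoff equal to $1$ near $0$.

**Lemma 5.** *Let $F$ be an $\eta$-solution on $[0,T]$ with $a\le C$ and $LG\le C\langle r\rangle$. Then $\frac d{dt}\int|v|^2F=6\eta\int F$, and $\int F\log F$ is nonincreasing.*

*Proof.* For radial test functions $\varphi$, (3) and (4) give

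$$
\frac d{dt}\int F\varphi=\int F\Big[\tilde a\Delta\varphi+(LG-3a-r^2b)\frac{\varphi_r}r\Big].
$$

For $\varphi=|v|^2\zeta_n$ the integrand is bounded by $C\langle v\rangle F$. As $n\to\infty$, the right side tends to $6\eta\int F+2\int F(LG-r^2b)$. The last integral vanishes, because by Fubini

$$\int_0^\infty r^4bf\,dr=\int_0^\infty rf(r)\int_0^ru^2Lf\,du\,dr=\int_0^\infty u^2LfG\,du .$$

For the entropy, let $\Phi(x)=(x+\sigma)\log(1+x/\sigma)-x$ with $\sigma>0$, and multiply (3) by $\Phi'(F)\zeta_n$. The cutoff error is $\int\Phi(F)[\nabla\cdot(\tilde a\nabla\zeta_n)-bv\cdot\nabla\zeta_n]=O(1/n)$. Therefore

$$
\frac d{dt}\int\Phi(F)+\int\tilde a\frac{|\nabla F|^2}{F+\sigma}=\int LF\,\big(F\Phi'(F)-\Phi(F)\big)\le\int LF^2 .
$$

The right side is bounded in time, since $Lf$ is continuous and satisfies (6).

Integrate in time and let $\sigma\to0$. We have $\Phi(F)+(1+\log\sigma)F\to F\log F$ in $L^1$, and the mass is constant. By monotone convergence, it remains to show that $\int LF^2\le\int a|\nabla F|^2/F$. Cauchy–Schwarz gives

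$$f(u)^2\le\Big(\int_u^\infty|f_r|\,dr\Big)^2\le G(u)\int_u^\infty\frac{f_r^2}{rf}\,dr .$$

Multiply by $4\pi u^2L(u)$ and integrate in $u$. ∎

The next lemma bounds the density from below by the exterior mass. It needs no upper bound on the diffusion.

**Lemma 6.** *Let $F$ be an $\eta$-solution on $[0,T]$ with $G\le C_*Y/\langle r\rangle$. There is $\gamma=\gamma(C_*,k_0)>0$ with the following properties.*

*(a) Suppose $\delta>0$, $R\ge1$ and $Y(t,R)\le\delta$ for all $t$. Then $f\ge c\,(Y-\delta e^{\gamma T})$. The constant $c>0$ depends only on $\gamma T$, $R$ and a lower bound for $m^{-1}\min_{[0,R]}f(0,\cdot)$.*

*(b) Suppose $1\le p\le3$ and $Y\le C\langle r\rangle^pf$ at $t=0$. Then the same bound holds on $[0,T]$ with a larger constant.*

*Proof.* Fix a smooth nonincreasing function $\rho$ equal to $1$ on $[0,1]$ and to $1/x$ on $[2,\infty)$. For $0<\sigma\le1\le R$ and $1\le p\le3$, set

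$$
\psi=\sigma e^{-\gamma t}\big(\rho(r/R)/R\big)^p,\qquad Z=Y-\delta e^{\gamma t}.
$$

Then $\psi\le\sigma\min(1,2/r)^p$, so $r\psi\le2$. Also

$$r|\psi_r|+r^2|\psi_{rr}|\le C\psi\,\mathbf 1_{r\ge R}.$$

We claim that if $f>\psi Z$ at $t=0$, then this holds on $[0,T]$, provided that either

- (i) $Y(t,R)\le\delta$ for all $t$, or
- (ii) $R\ge e^{\gamma T}/\sigma$.

Part (a) follows from case (i), with $p=1$ and $\sigma$ small. For (b), choose $\sigma$ small independently of $R$ and $\delta$, choose $R$ as in (ii), and let $\delta\to0$.

Suppose the claim fails. By the energy bound, $Z<0$ outside a fixed ball. So there is a first contact point $(t,r)$, with $t>0$ and $f=\psi Z>0$.

Contact at $r=0$ is impossible. Indeed, $\psi Z$ equals its value at the origin up to $O(r^3)$. Contact there would give $\Delta F\ge0$, hence $f_t=\tilde a\Delta F+Lf^2\ge0$. But $(\psi Z)_t<0$ at the origin.

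So $r>0$. On $\{Z>0\}$ put $q=f/Z$ and $\theta=Y/Z\ge1$. Then

$$
(\log Z)_r=-r^2q,\qquad(\log Z)_t=-r^2\big[\tilde a(q_r-r^2q^2)+rbq\big]-\gamma(\theta-1).
$$

Equating the mixed derivatives, and using (4) and $\theta_r=(\theta-1)r^2q$, we get

$$
q_t=\tilde a\Delta q+(a_r+rb-2\tilde ar^2q)q_r-r(LG+a+4\eta)q^2+Lfq+\gamma(\theta-1)q .\tag{7}
$$

At the contact time, for $u\le r$, we have $q(u)\ge\psi(u)\ge q(r)$ and $\theta(u)\le\theta(r)$. So (6) gives

$$
(LG)(u)=(Lf)(u)\,\frac{G(u)}{Y(u)}\,\frac{\theta(u)}{q(u)}\le\frac{C\theta(r)}{u\langle u\rangle q(r)} .
$$

Inserting this in the definition of $a$, we obtain at the contact point

$$
(LG+a)\,q\le\frac{C\theta}{r\langle r\rangle}.\tag{8}
$$

At that point we also have $q_t\le-\gamma q$, $q_r=\psi_r\le0$ and $\Delta q\ge\Delta\psi$. Drop the nonnegative terms $Lfq$ and $-2\tilde ar^2qq_r$ from (7). Using (8), $rq\le2$ and $rb\le C$, we find

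$$
\begin{aligned}
\gamma\theta q&\le r(LG+a+4\eta)q^2+C\mathbf 1_{r\ge R}\Big(\frac{LG+a+\eta}{r^2}+b\Big)q\\
&\le C\theta q+C\mathbf 1_{r\ge R}\,\theta r^{-4}.
\end{aligned}
$$

In case (i), $Z>0$ forces $r<R$. In case (ii), $r\ge R$ implies $r^4q=r^4\psi\ge\sigma e^{-\gamma T}R/8\ge1/8$. In both cases $\gamma\le C(C_*,k_0)$. Choosing $\gamma$ larger gives a contradiction. ∎

## 4. Proof of Theorem 1

### Step 1. The regularized problem

Fix $0<\eta\le1$. We construct an $\eta$-solution on $[0,1/\eta]$ with datum $F_0^\eta=e^{-\eta|v|^2}F_0$.

Consider the linear problems

$$U_t=\nabla\cdot(A\nabla U+\beta U),\qquad U(0)=F_0^\eta,$$

where $\eta\le A\le\eta+A_0$ and $|\beta|$ is at most the constant bounding $rb$ through (6). Their solutions are positive and conserve mass. The estimate

$$\frac d{dt}\|U\|_2^2\le\frac{\|\beta\|_\infty^2}{2\eta}\|U\|_2^2$$

gives $\|U\|_1+\|U\|_2\le N_0$, with $N_0$ independent of $A_0$.

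The function $\Lambda_\eta$ is bounded, and $4\pi G\le\int F/|v|\le C(\|F\|_1+\|F\|_2)$. So we can fix $A_0$ such that $a[F]\le A_0$ whenever $\|F\|_1+\|F\|_2\le N_0$. By (P1) and (P2), all the solutions $U$ then satisfy $U\le Ce^{-|v|}$ and a fixed Hölder bound on each compact set.

Let $\mathcal K$ be the set of nonnegative radial functions satisfying all these bounds. It is convex, and compact in the uniform norm. Map $F\in\mathcal K$ to the solution $U\in\mathcal K$ with $A=\eta+a[F]$ and $\beta=b[F]v$. This map is continuous, by Lemma 3, the uniform $L^2$ bound on $\nabla U$, and uniqueness for the linear problem. Schauder's theorem gives a fixed point $F^\eta$.

Alternating Lemma 3 and (P3) bounds all $v$-derivatives of $F^\eta,a,b$ locally for $t>0$. These derivatives are jointly continuous by interpolation, and so is $\partial_tF^\eta$ by the equation. Thus $F^\eta$ is an $\eta$-solution. Since $LG$ is bounded, Lemma 5 applies to it.

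Now fix $T\ge1$ and let $\eta\le1/T$. We omit the index $\eta$. In the rest of this section, constants depend on $F_0,k_0,T$ but **not on $\eta$**.

### Step 2. No concentration

The mass lies between two positive constants. By Lemma 5, the energy and entropy are bounded above, so $\int F\log_+F\le C$. Hence there is $r_0\in(0,1]$ such that $Y(t,r_0)\ge m/2$ for all $t$. Hölder's inequality gives $Y\le G^{2/3}(\int_0^\infty x^4f\,dx)^{1/3}$, so $G(t,r_0)\ge c$. By Lemma 4(a),

$$r^2b^2\le C_1a\qquad\text{for }r\le r_0 .$$

Let $h=Ae^{2C_1t}r^{5/2}$. For $0<r\le r_0$,

$$
\frac{\mathcal Ph}h=2C_1+\frac{5\tilde a}{4r^2}-\frac52b\ \ge\ \frac34C_1+\frac5{4C_1}(b-C_1)^2>0 .
$$

For large $A$ we have $M\le h$ at $t=0$, at $r=0$ and at $r=r_0$. Comparison gives $M\le C\min(r^{5/2},1)$. Consequently,

$$
I=\int_0^\infty f\,dr=2\int_0^\infty\frac M{r^3}\,dr\le C,\qquad G\le I+m\le C .
$$

Lemma 4(b) now gives $a\ge c$ on $[0,r_0]$. Since $r^3a$ is nondecreasing and $G\le Y/r$, we conclude that

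$$
a\ge c\langle r\rangle^{-3},\qquad G\le C_*Y/\langle r\rangle .\tag{9}
$$

### Step 3. Two more mass barriers

Fix $R\ge1$. By (9) and Lemma 4(a), $rb\le\mu a$ on $[0,R+1]$ for some $\mu=\mu(R)$. The function $h(r)=\int_0^rx^2e^{-\mu x}dx$ therefore satisfies

$$\mathcal Ph=r^2e^{-\mu r}(\mu\tilde a-rb)\ge0\qquad\text{on }(0,R+1].$$

Take $R=1$ and compare $M$ with a large multiple of $h$. This gives $M\le Cr^3$, so by Lemma 4(c),

$$b\le C\langle r\rangle^{-3}\ell(r).\tag{10}$$

For general $R$, let $\sigma=\inf_{B_{R+1}}e^{-|v|^2}F_0>0$. The function $\sigma(h(R+1)-h(r))$ is a subsolution. It lies below $Y$ at $t=0$, at $r=0$ and at $r=R+1$. Hence

$$Y(t,R)\ge c_R>0 .\tag{11}$$

### Step 4. Positivity and an upper bound for the diffusion

Put $\delta=c_Re^{-\gamma T}/2$, with $\gamma$ from Lemma 6. By the energy bound there is $R'\ge1$, independent of $\eta$, with $Y(t,R')\le\delta$. Lemma 6(a), (9) and (11) give

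$$f\ge c_R'>0\qquad\text{on }[0,T]\times[0,R].$$

On this set $G\le Cf/c'_R$. Hence $a\le Cb/c_R'\le C_R$, by (10).

### Step 5. Passage to the limit

On each ball, (3) is now uniformly parabolic with bounded drift, uniformly in $\eta$. By (P1), the functions $F^\eta$ have uniform Hölder bounds on compact subsets of $[0,T]\times\mathbb R^3$. For $r\ge1$ we have

$$
F_t=\tilde a\Delta F+(a_r+rb)\,\partial_rF+(Lf)F,\qquad0\le Lf\le C .\tag{12}
$$

Each $F^\eta$ tends to $0$ at infinity, so the maximum principle gives $F^\eta\le C$ everywhere.

By Step 4, Lemma 3 applies uniformly in $\eta$. Alternating it with (P3) bounds every $v$-derivative on compact subsets of $\{t>0\}$.

A diagonal subsequence therefore converges locally uniformly on $[0,\infty)\times\mathbb R^3$, together with all $v$-derivatives for $t>0$. The limit is positive, and the coefficients converge by Lemma 3. The energy bound passes to the limit and prevents loss of mass. Thus the limit is a global isotropic classical solution, smooth in $v$ for $t>0$. By (2), $\varepsilon\ne0$. ∎

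## 5. Proof of Theorem 2

Let $F$ be **any** isotropic classical solution on $[0,T]$. Constants may now depend on $F$ and $T$. The symbol $\asymp$ denotes two-sided bounds with such constants.

By positivity, continuity and boundedness, $G\le C_*Y/\langle r\rangle$ and $M\le Cr^3$. In particular (10) holds. The coefficient $a$ is positive and continuous, and $r^3a$ is nondecreasing, so (9) holds too.

Suppose $Y\le C\langle r\rangle^pf$ at $t=0$, with $1\le p\le3$. Lemma 6(b) gives $G\le C\langle r\rangle^{p-1}f$ on $[0,T]$. By (6), the continuity of $L$, and (10),

$$
LG\le C\langle r\rangle^{p-2},\qquad a\le C\langle r\rangle^{p-1}b\le C\langle r\rangle^{p-4}\ell(r).\tag{13}
$$

With $p=3$, Lemma 5 proves part (a).

For part (b), we use the elementary estimates

$$
\int_r^\infty x^2w\,dx\asymp\langle r\rangle^{3-s}w,\qquad\Gamma(r):=\int_r^\infty xw\,dx\asymp\langle r\rangle^{2-s}w .
$$

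They show that the hypothesis of (a) holds, and that (13) holds with $p=3-s$.

### Step 1. Propagation of the tail

For $r\ge1$, (4), (10) and (13) give

$$a\le Cr^{-1-s}\ell,\qquad|a_r|\le Cr^{-s},\qquad rb\le Cr^{-2}\ell .$$

Also $|\nabla w|\le Cr^{s-1}w$ and $|\Delta w|\le Cr^{2s-2}w$. So the linear operator on the right of (12) has bounded coefficients and maps $w$ to $O(w)$.

For large $A$, the functions $Ae^{At}w$ and $A^{-1}e^{-At}w$ are thus a supersolution and a subsolution on $r\ge1$. They enclose $F$ at $t=0$ and at $r=1$. The maximum principle for bounded solutions gives

$$F\asymp w,\qquad G/f\asymp\langle r\rangle^{2-s}.\tag{14}$$

### Step 2. The dielectric function at large speed

Let $|v_0|=u$ be large, and put $\varrho=c_1u^{-3}$ with $c_1$ small. By (9) and $|a_r|\le C$, we have $a(t,v)\asymp a(t,v_0)$ on $B_{2\varrho}(v_0)$. Change variables by $v=v_0+\varrho y$ and $d\tau=\varrho^{-2}a(t,v_0)\,dt$. Then (3) becomes uniformly parabolic with bounded drift, uniformly in $v_0$. On this ball, $F$ and $\nabla F_0$ are $O(u^{-5})$. So (P1) and (14) give

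$$
|f(t,x)-f(t,u)|\le Cu^{-5}\min\{1,(u^3|x-u|)^\alpha\}\qquad\text{for }|x-u|\le1 .\tag{15}
$$

Since $f$ is even,

$$u^2\chi(u)+4\pi m=\mathcal C[2\pi x^3f](u).\tag{16}$$

By (15), the region $|x-u|\le1$ contributes $O(u^{-2}\log u)$ to the right side. The remaining contribution tends to $0$ by dominated convergence, since $|x|^3w\in L^1(\mathbb R)$. Hence, uniformly in $t$,

$$\chi(u)=-4\pi m\,u^{-2}(1+o(1)),\qquad0<\operatorname{Im}\chi(u)\le Cu^{-4}.\tag{17}$$

By (5), $2\pi^2uLf=\Theta(\chi(u))=16\pi^4m\,u^{-2}(1+o(1))$. At a Maxwellian this recovers the asymptotics in [14]. Together with (13) and (14), it gives

$$
Lf\asymp\langle r\rangle^{-3},\qquad LG\asymp\langle r\rangle^{-1-s},\qquad c\langle r\rangle^{-1-s}\le a\le C\langle r\rangle^{-1-s}\ell .\tag{18}
$$

In particular,

$$
a\langle r\rangle^{2s-2}+\frac{r^2b^2}a\le C\langle r\rangle^{s-3}\ell^2\le C .\tag{19}
$$

### Step 3. A weighted energy inequality

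Let $W_j=w^{-2}\langle v\rangle^{-j}$, with $j\in\{5/2,4\}$. Suppose that

$$g_t=\nabla\cdot(a\nabla g+bvg+J),\qquad g(0)=0,\qquad|g|\le Cw .$$

Multiply by $gW_j\zeta_n^2$. Young's inequality, (19) and $|\nabla W_j|\le C\langle v\rangle^{s-1}W_j$ give

$$
\frac d{dt}\int g^2W_j\zeta_n^2+\int a|\nabla g|^2W_j\zeta_n^2\le C\int\Big(g^2+\frac{|J|^2}a\Big)W_j\zeta_n^2+Cn^{1-j}.
$$

Apply Gronwall's lemma and let $n\to\infty$:

$$
\int g(t)^2W_j+\int_0^t\!\!\int a|\nabla g|^2W_j\le C\int_0^t\!\!\int\frac{|J|^2}aW_j .\tag{20}
$$

Take $g=F-F_0$, $J=a\nabla F_0+bvF_0$ and $j=5/2$. By (19), both $|J|^2W_j/a$ and $a|\nabla F_0|^2W_j$ are at most $C\langle v\rangle^{-7/2}\ell^2$, which is integrable. Hence $\int_0^T\!\int a|\nabla F|^2W_{5/2}<\infty$.

Near the origin, $F$ is in $C^{\alpha/2,\alpha}$ up to $t=0$, for some $\alpha>0$. Apply (P3) to $F-F(t,v_0)$ on the cylinder of radius $\frac12\min(1,\sqrt t)$ with top center $(t,v_0)$. This gives $\|\nabla F(t)\|_{L^\infty(B_1)}\le Ct^{(\alpha-1)/2}$. Therefore

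$$
D_F(t):=1+\|\nabla F\|_{L^\infty(B_1)}^2+\int a|\nabla F|^2W_{5/2}\quad\text{belongs to }L^1(0,T).\tag{21}
$$

### Step 4. Differences of the coefficients

Let $F_1,F_2$ be two solutions with datum $F_0$. Write $g=F_1-F_2$, and use the same letter for its even profile. For any other quantity $Q$, write $[Q]=Q_1-Q_2$. Set

$$N(t)^2=\int g^2W_4\,dv,$$

which is bounded by (14), and

$$
E(u)=\langle u\rangle^2|[\chi]|+\frac{|[G]|}{\Gamma}+\mathbf 1_{u\ge1}\frac{|g|}w .
$$

We claim that

$$\int_0^\infty E^2\langle u\rangle^{-2}du\le CN^2 .\tag{22}$$

For the first term of $E$, the two masses agree. So (16) and (H) give

$$\|\langle u\rangle^2[\chi]\|_{L^2(\mathbb R)}\le C\|x\langle x\rangle^2g\|_{L^2(\mathbb R)}\le CN .$$

For the second term, Cauchy–Schwarz gives $|[G]|\le CN$, which handles $u\le1$. For $u\ge1$, Jensen's inequality and Fubini give

$$
\int_1^\infty\frac{[G]^2}{u^2\Gamma^2}\,du\le\int_1^\infty\frac{g^2}{w^2}\,xw\int_1^x\frac{du}{u^2\Gamma(u)}\,dx\le C\int_1^\infty\frac{g^2}{w^2x^2}\,dx\le CN^2,
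$$

because the inner integral is at most $C/(x^3w(x))$. The bound for the third term is immediate. This proves (22).

For large $u$, (5) and (17) show that $|\nabla\Theta|\le C\ell(u)$ on the segment joining $\chi_1(u)$ to $\chi_2(u)$. Hence $|[Lf]|\le Cu^{-1}\ell\,|[\chi]|$. By (14), also $|[G/f]|\le Cu^{2-s}E$.

On bounded intervals, $\chi_1$ and $\chi_2$ stay in a compact subset of $\mathbb C\setminus[-K,0]$, so $|[L]|\le C|[\chi]|$. Writing $LG=(Lf)(G/f)$ for large $u$ and using (18), we get for all $u>0$

$$
|[LG]|\le C\langle u\rangle^{-1-s}\ell E,\qquad|[Lf]|\le C\langle u\rangle^{-3}\ell E+C\mathbf 1_{u\le1}|g| .
$$

Insert these in the definitions of $a$ and $b$. Cauchy–Schwarz and (22) yield

$$
\begin{aligned}
&|[a]|+r|[b]|\le Cr^{-1/2}N&&(r\le1),\\
&|[a]|\le Cr^{-1/2-s}\ell N,\qquad r|[b]|\le Cr^{-3/2}\ell N&&(r\ge1).
\end{aligned}\tag{23}
$$

### Step 5. Uniqueness

The difference $g$ solves the equation of Step 3, with coefficients $a_1,b_1$ and

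$$J=[a]\nabla F_2+[b]\,vF_2 .$$

For $r\ge1$, (18) and (23) give

$$
\frac{|J|^2}{a_1}W_4\le CN^2\big(r\ell^2\,a_2|\nabla F_2|^2W_4+r^{s-6}\ell^2\big).
$$

Here $r\ell^2W_4\le CW_{5/2}$, and $r^{s-6}\ell^2$ is integrable on $\{|v|\ge1\}$. For $r\le1$, (23) gives $|J|^2W_4/a_1\le CN^2r^{-1}(1+|\nabla F_2|^2)$. So (20) with $j=4$ yields

$$N(t)^2\le C\int_0^tD_{F_2}(\tau)\,N(\tau)^2\,d\tau .$$

By (21) and Gronwall's lemma, $N\equiv0$. Hence $F_1=F_2$. ∎
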